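\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\sss}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}

\title[Serrin domains of every genus]{Non-isoparametric Serrin domains of $\sss^n$ with connected boundary of every genus}
\author{Claude}
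\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the topology of the domains $\Omega$ of the round sphere $\sss^n$ on which the system
\[
\begin{cases}
-\Delta u=1 & \text{in }\Omega\\ u=0,\quad \partial_\nu u=\text{const.} & \text{on }\partial\Omega
\end{cases}
\]
has a solution. For every $n\geq3$ we construct such domains that are diffeomorphic to a ball but are not geodesic balls. This answers a question of Bisterzo and Sakaguchi, and shows that the rigidity theorem of Espinar and Mazet in $\sss^2$ fails in every higher dimension. For every $g\geq1$ we also construct non-isoparametric examples that are handlebodies of genus $g$, with volume arbitrarily close to $0$ or to $|\sss^n|$. In particular, every closed connected orientable surface bounds a non-isoparametric Serrin domain of $\sss^3$. The domains are obtained by joining balls and tubes through small necks modelled on entire solutions of the one-phase Bernoulli problem.
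\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subsetneq\sss^n$ be a smooth domain of the unit sphere, with outward unit normal $\nu$. We consider the problem
\begin{equation}\label{Eq:Torsion}
\begin{cases}
-\Delta u=1 & \text{in }\Omega\\ u=0 & \text{on }\partial\Omega\\ \partial_\nu u=-c & \text{on }\partial\Omega,
\end{cases}
\end{equation}
where $c$ is a constant, necessarily equal to $|\Omega|/|\partial\Omega|$. In $\rr^n$, the only bounded domains on which it can be solved are balls, by the theorem of J.~Serrin \cite{Se71} (see also \cite{We71}).

\begin{definition}
We call $\Omega$ a \textnormal{Serrin domain}, with constant $c$, if \eqref{Eq:Torsion} has a solution.
\end{definition}

R.~Molzon \cite{Mo91} and S.~Kumaresan and J.~Prajapat \cite{KP98} extended Serrin's theorem to domains contained in a hemisphere. In the whole sphere it fails, because a domain bounded by a connected isoparametric hypersurface is a Serrin domain \cite{Sh00}. Non-isoparametric examples were found by M.~M.~Fall, I.~A.~Minlend and T.~Weth \cite{FMW}; they bifurcate from neighbourhoods of the equator and have two boundary components. A.~Bisterzo and S.~Sakaguchi \cite{BS} then obtained non-isoparametric examples in $\sss^3$ with connected boundary. Theirs are solid tori, which bifurcate from tubes around a great circle and have volume close to $0$ or to $|\sss^3|$. They left open the following problem \cite[Question 5]{BS}.
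\medskip
\begin{enumerate}
\item[1.] \textit{If the boundary of a Serrin domain of $\sss^n$ is connected and simply connected, must the domain be a geodesic ball?}
\end{enumerate}
\medskip
For $n\geq5$, the tubes around a great $2$-sphere have the simply connected boundary $\sss^2\times\sss^{n-3}$. The real issue is therefore whether the boundary can be a non-round sphere. In $\sss^2$ it cannot, by the theorem of J.~M.~Espinar and L.~Mazet \cite{EM19}. The analogy with constant mean curvature surfaces would suggest rigidity in $\sss^3$ as well, since spheres of constant mean curvature are round there. On the other hand, D.~Ruiz, P.~Sicbaldi and J.~Wu \cite{RSW} found non-round contractible domains for a different equation, with nonlinearity proportional to $u^p-u$.

To our knowledge, the only surfaces known to bound a Serrin domain of $\sss^3$ with connected boundary are round spheres and tori. (The domains of \cite{HKM}, with many spherical boundary components, solve an eigenvalue problem.) This raises a second question.
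\medskip
\begin{enumerate}
\item[2.] \textit{Which closed connected surfaces bound a non-isoparametric Serrin domain of $\sss^3$?}
\end{enumerate}
\medskip
We answer both. By the \emph{handlebody of genus $g$} we mean the boundary connected sum of $g$ copies of $\sss^1\times\overline{B^{n-1}}$; for $g=0$ it is the closed $n$-ball.

\begin{theorem}\label{Thm:Main}
Let $n\geq3$ and $g\geq0$. There are uncountably many pairwise non-congruent Serrin domains $\Omega\subset\sss^n$ such that
\begin{enumerate}
\item $\overline\Omega$ is diffeomorphic to the handlebody of genus $g$;
\item $\partial\Omega$ is connected and real analytic, and its mean curvature is not constant. In particular, $\Omega$ is neither a geodesic ball nor an isoparametric tube.
\end{enumerate}
If $g\geq1$, the volumes of these domains can be taken arbitrarily close to $0$, and also arbitrarily close to $|\sss^n|$.
\end{theorem}

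Thus the answer to Question 1 is negative for every $n\geq3$, even for spherical boundaries, and the answer to Question 2 is: all the orientable ones. For $n=3$ and $g=1$ we obtain, by a different construction, tori with the properties listed in the main theorem of \cite{BS} (see Remark \ref{Rmk:Intrinsic}).

\begin{remark}
The examples with $g=0$ are close to the union of a geodesic ball and a tube around a great $\sss^{n-2}$, which touch along an $(n-2)$-sphere. In $\sss^3$ this is a ball plugging the hole of a solid torus. Their volumes are not close to $0$ or to $|\sss^n|$, and we do not know whether non-round examples of genus $0$ exist with such volumes.
\end{remark}

\subsection{Main tools and structure of the paper}
Bifurcation does not change the topology of a domain, so we use gluing instead. The necks are modelled on solutions of the one-phase Bernoulli problem
\begin{equation}\label{Eq:Bernoulli}
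\Delta U=0\ \text{ and }\ U>0\ \text{ in }\cN\subset\rr^k,\qquad U=0\ \text{ and }\ |\nabla U|=1\ \text{ on }\partial\cN .
\end{equation}
For $g=0$ we take $k=2$ and the explicit double hairpin of L.~Hauswirth, F.~H\'elein and F.~Pacard \cite{HHP}, placed along an $(n-2)$-sphere. For $g\geq1$ we take $k=n$ and the solution described below. The case $g=0$ does not depend on this result. We write $H=\operatorname{div}\nu$ for the mean curvature of the boundary.

\begin{theorem}[\cite{LWW,FFS,LWWY}]\label{Thm:Neck}
Let $k\geq3$ and write $x=(y,z)\in\rr^{k-1}\times\rr$. Problem \eqref{Eq:Bernoulli} has a solution $(\cN,U)$, smooth up to the boundary, with the following properties.
\begin{enumerate}
\item $U$ depends only on $|y|$ and $|z|$, and $\rr^k\setminus\cN=\{|y|\geq r_*,\ |z|\leq\beta(|y|)\}$, where $r_*>0$, $\beta$ is increasing and $\beta(r_*)=0$.
\item There is $h>0$ such that $U=|z|-h+O(|x|^{2-k})$ in $\cN$ as $|x|\to\infty$.
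\item Let $\phi\in C^\infty(\overline\cN)$ be harmonic, with $\partial_\nu\phi+H\phi=0$ on $\partial\cN$. If $\nabla\phi\in L^2(\cN)$ and $\phi\to0$ at infinity along $\partial\cN$, then $\phi$ is a linear combination of $\partial_{y_1}U,\dots,\partial_{y_{k-1}}U$.
\end{enumerate}
\end{theorem}

Item (1) is due to Liu, Wang and Wei \cite[Theorem 1]{LWW}, item (2) to Fern\'andez-Real, Florit-Simon and Serra \cite[Remarks 1.4 and 1.5]{FFS}, and item (3) to Liu, Wang, Wei and Yang \cite[Theorem 1.1(ii)]{LWWY}.

The closest earlier constructions are planar. D\'avila, del Pino, Musso and Wheeler used the hairpin as a neck between a disc and a strip in \cite{DDMW}, and they also desingularized a periodic chain of tangent discs (see the account in \cite{HM}). The general scheme, with chains of spheres and a balancing condition, comes from the theory of constant mean curvature surfaces; see \cite{Ka90}, and \cite{Bu} for the sphere.

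Section \ref{Sec:Prelim} introduces the tubes, the necks and their linearized problems, whose kernels are studied in Section \ref{Sec:Jacobi}. In Section \ref{Sec:Approx} we build approximate solutions, and in Section \ref{Sec:Gluing} we correct them and prove Theorem \ref{Thm:Main}. Appendix \ref{Sec:AppA} contains two technical lemmas. Appendix \ref{Sec:AppB} proves a non-resonance property needed for small volumes.

\section{Notation and preliminaries}\label{Sec:Prelim}

Given a length scale $\rho$, we write $f=O_*(m)$ if $|\nabla^jf|\leq C_jm\rho^{-j}$ for all $j\geq0$. For functions on a boundary the derivatives are tangential. On the ends of a neck the scale is $|x|$.

\subsection{Setting}
Let $0\leq p\leq n-2$ and $q=n-1-p$. Let $\theta$ be the distance from a great sphere $\sss^p\subset\sss^n$, or from a single point if $p=0$, and let $D_p(T)=\{\theta<T\}$. Here $T<\pi/2$ if $p\geq1$, and $T<\pi$ if $p=0$. The metric is $d\theta^2+\sin^2\theta\,g_{\sss^q}+\cos^2\theta\,g_{\sss^p}$. Set
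\[
A(\theta)=\sin^q\theta\cos^p\theta,\qquad a_p(\theta)=\frac1{A(\theta)}\int_0^\theta A .
\]
Then $a_p$ is odd, $a_p(\theta)=\theta/(q+1)+O(\theta^3)$, and
\begin{equation}\label{Eq:a}
a_p'+\frac{A'}{A}a_p=1,\qquad (Aa_p')'=A\Big(\frac q{\sin^2\theta}+\frac p{\cos^2\theta}\Big)a_p .
\end{equation}
In particular $a_p'>0$. The function $V=\int_\theta^Ta_p$ is smooth in a neighbourhood of $\overline{D_p(T)}$ and solves \eqref{Eq:Torsion} with $c=a_p(T)$.

\subsection{The necks}
For $k=2$, the hairpin $(\cN,U)$ is given by
\[
z+iy=\zeta+\sinh\zeta,\qquad U=\operatorname{Re}\cosh\zeta,\qquad|\operatorname{Im}\zeta|<\pi/2 .
\]
Thus $\cN=\{|y|<\frac\pi2+\cosh z\}$, the function $U$ is even in $y$ and in $z$, and
\begin{equation}\label{Eq:Gauss}
\partial_zU-i\partial_yU=\tanh(\zeta/2).
\end{equation}
For $k\geq3$, $(\cN,U)$ is the solution of Theorem \ref{Thm:Neck}. In both cases $\cN$ has two ends, on which $\pm z>0$, and on them
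\begin{equation}\label{Eq:Ends}
U=\begin{cases}\pm z-\log(2|x|)+O_*(|x|^{-1}\log|x|)&\text{if }k=2\\ \pm z-h+O_*(|x|^{-1})&\text{if }k\geq3.\end{cases}
\end{equation}
For $k=2$ and $z>0$ this follows from $\cosh\zeta=z+iy-\zeta+e^{-\zeta}$. For $k\geq3$, Theorem \ref{Thm:Neck}(2) says that on a dyadic annulus, rescaled to unit size, each end is $O(|x|^{1-k})$-close to a half-space solution. The regularity of flat free boundaries \cite{DS,KN} and the Schauder estimates for the partial hodograph transform give the same bound for all derivatives.

We extend $U$ from each end to the cone $\{\pm z>-|x|/10\}$, for large $|x|$, preserving \eqref{Eq:Ends} and the symmetries. This is done by a standard extension operator on dyadic annuli. The two extensions are regarded as different functions.

The function $|\nabla U|^2$ is subharmonic, vanishes at the origin, and equals $1$ on $\partial\cN$ and at infinity. Hopf's lemma gives
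\begin{equation}\label{Eq:Hneg}
-2H=\partial_\nu|\nabla U|^2>0\quad\text{on }\partial\cN.
\end{equation}

\subsection{Linearization and spectrum}
The linearized boundary operators of \eqref{Eq:Torsion} and \eqref{Eq:Bernoulli} are, respectively,
\[
\cB=\partial_\nu+H-\frac1c\qquad\text{and}\qquad\cB_0=\partial_\nu+H
\]
(see Lemma \ref{Lem:F}). A \emph{Jacobi field} is a harmonic function, smooth up to the boundary, which is annihilated by the relevant boundary operator. We shall use the standard fact that, for these Robin problems in $k$ variables, an isolated boundary singularity is removable if the solution grows more slowly than the fundamental solution.

On $D_p(T)$ we separate variables, as in \cite{FMW,BS}. Let $Y_i$ and $Z_j$ be spherical harmonics of degrees $i$ and $j$ on $\sss^q$ and $\sss^p$. The function $L_{ij}(\theta)Y_iZ_j$ is harmonic when $L_{ij}$ is the positive solution, regular at $0$, of
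\[
(AL')'=AW_{ij}L,\qquad W_{ij}=\frac{i(i+q-1)}{\sin^2\theta}+\frac{j(j+p-1)}{\cos^2\theta}.
\]
For $p=0$ the index $j$ and the second term are absent. By \eqref{Eq:a} we may take $L_{11}=a_p$, and $H-1/c=-a_p'(T)/a_p(T)$. Hence $\cB$ acts on the mode $(i,j)$ as multiplication by
\begin{equation}\label{Eq:sigma}
\sigma_{ij}(T)=\frac{L_{ij}'(T)}{L_{ij}(T)}-\frac{a_p'(T)}{a_p(T)}=\frac{1}{(AL_{ij}a_p)(T)}\int_0^T(W_{ij}-W_{11})AL_{ij}a_p\,d\theta .
\end{equation}
The Jacobi fields are spanned by the modes with $\sigma_{ij}(T)=0$.

\section{Properties of the Jacobi fields}\label{Sec:Jacobi}

\subsection{First case: balls and tubes}

\begin{proposition}\label{Prop:Tubes}
The following properties hold.
\begin{enumerate}
\item The Jacobi fields of a geodesic ball with centre $P$ are the functions $a_0(\theta)\langle\omega,v\rangle$, where $v\in T_P\sss^n$ and $\omega\in T_P\sss^n$ is the unit direction from $P$.
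\item There are $R_*,T_*>0$ with $R_*+T_*=\pi/2$ and $a_0(R_*)=a_{n-2}(T_*)$. The tube $D_{n-2}(T_*)$ has no nonzero Jacobi field invariant under the group $O(n-1)$ acting on its core.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) For $p=0$, the integrand in \eqref{Eq:sigma} has the sign of $i-1$.

(2) The function $a_0(\pi/2-T)-a_{n-2}(T)$ is decreasing and changes sign in $(0,\pi/2)$, which gives $T_*$. For $R,T<\pi/2$,
\begin{gather*}
a_0(R)\leq\frac{1}{\sin^{n-1}R\cos R}\int_0^R\sin^{n-1}\theta\cos\theta\,d\theta=\frac{\tan R}n,\\
a_{n-2}(T)=\frac{(1+\tan^2T)^{(n-1)/2}-1}{(n-1)\tan T}\geq\frac{\tan T}2 .
\end{gather*}
Hence $\tan^2T_*\leq2/n$. The invariant modes are those with $j=0$, and $q=1$, so
\[
W_{i0}-W_{11}=\frac{i^2-1-(n-2)\tan^2\theta}{\sin^2\theta}.
\]
On $(0,T_*)$ this is negative for $i\leq1$ and positive for $i\geq2$. Thus no $\sigma_{i0}(T_*)$ vanishes.
\end{proof}

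Thin tubes around a great circle are degenerate for a sequence of radii; this is the source of the bifurcations in \cite{BS}. We need to avoid those radii.

\begin{proposition}\label{Prop:Nonres}
For large $N\in\mathbb N$, define $R_N$ and $T_N$ by
\[
a_0(R_N)=a_1(T_N),\qquad2T_N+2NR_N=\pi .
\]
For infinitely many $N$, every Jacobi field of $D_1(T_N)$ belongs to the mode $(1,1)$.
\end{proposition}

\noindent The proof is in Appendix \ref{Sec:AppB}.

\subsection{Second case: the necks}
We shall build barriers from the functions $\psi_{s,\kappa}=|x|^s(1+\kappa z/|x|)$ on $\rr^k$. They satisfy
\begin{equation}\label{Eq:psi}
\begin{gathered}
\Delta_x\psi_{s,\kappa}=|x|^{s-2}\Big(s(s+k-2)+\kappa(s-1)(s+k-1)\frac z{|x|}\Big),\\
\partial_z\psi_{s,\kappa}=\kappa|x|^{s-1}\quad\text{on }\{z=0\}.
\end{gathered}
\end{equation}
They are used on the upper end; on the lower end we replace $z$ by $-z$.

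\begin{proposition}\label{Prop:NeckKernel}
Let $\phi$ be a Jacobi field of $\cN$ with $\phi(-y,z)=\phi(y,z)$.
\begin{enumerate}
\item If $k=2$ and $\phi$ is bounded, then $\phi$ is a multiple of $\partial_zU$.
\item If $k\geq3$ and $|\phi|\leq C(1+|x|)^{-1/2}$, then $\phi=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We use the Gauss map, as is customary for minimal surfaces (compare \cite{BK}). By \eqref{Eq:Gauss}, $w=\partial_zU-i\partial_yU$ maps $\cN$ conformally onto the unit disc, and sends the two ends to $\pm1$. On $\partial\cN$ we have $\nu=-\nabla U$, so the conformal factor equals $|H|=-H$. Thus $\phi$ becomes a bounded harmonic function on the disc with $\partial_r\phi=\phi$ on the circle minus $\{\pm1\}$. The two singularities are removable, and a Fourier expansion shows that $\phi$ is a combination of $\operatorname{Re}w=\partial_zU$ and $\operatorname{Im}w=-\partial_yU$. The latter is odd in $y$.

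(2) Let $s\in\{-\frac14,\frac94-k\}\subset(2-k,0)$, and let $\kappa<0$ be small. By \eqref{Eq:psi} and \eqref{Eq:Ends}, we have $-\Delta\psi_{s,\kappa}>0$ and $\cB_0\psi_{s,\kappa}>0$ on each end, for large $|x|$. Since $\phi=o(|x|^{-1/4})$, Lemma \ref{Lem:Comparison} gives $|\phi|\leq M\psi_{9/4-k,\kappa}+\eta\psi_{-1/4,\kappa}$ there, for a fixed $M$ and every $\eta>0$. Letting $\eta\to0$ and using the Schauder estimates, we get $|\nabla\phi|\leq C|x|^{5/4-k}$, which is square integrable at infinity. By Theorem \ref{Thm:Neck}(3), $\phi$ is odd in $y$. Hence $\phi=0$.
\end{proof}

\section{Approximate solutions}\label{Sec:Approx}

\subsection{Four configurations}
Let $X_1,\dots,X_{n+1}$ be the coordinates of $\rr^{n+1}$ and let
\[
\gamma(t)=(\cos t,0,\sin t,0,\dots,0).
\]
Let $\iota$ be the involution which fixes $X_1,X_3$ and changes the sign of all other coordinates. Let $K$ be the Killing field of the rotations of the $(X_1,X_3)$-plane, so that $K=\gamma'$ along $\gamma$.

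A configuration consists of a compact group $G\subset O(n+1)$ containing $\iota$, a limit constant $c_*$, and a $G$-invariant family of balls and tubes, called \emph{pieces}. All the pieces have the same constant $c<c_*$, which is close to $c_*$. It determines the radii $R$ of the balls and $T$ of the tubes. Consecutive pieces along $\gamma$ are separated by short gaps, which close up as $c\to c_*$. A neck will be placed in each of these gaps and in their images under $G$.

\begin{enumerate}
\item[(A)] \emph{Genus $0$.} The pieces are the ball centred at $\gamma(0)$ and the tube around $\{X_1=X_2=0\}$, and $c_*=a_0(R_*)$. The group is generated by $X_2\mapsto-X_2$ and by $O(n-1)$ acting on $X_3,\dots,X_{n+1}$. There is one neck, along an $(n-2)$-sphere.

\item[(B)] \emph{Genus $g\geq1$, large volume.} The pieces are the balls centred at $\gamma(0)$ and $\gamma(\pi)$, and $c_*=a_0(\pi/2)$. The group is generated by $\iota$ and the rotation of angle $2\pi/(g+1)$ of the $(X_3,X_4)$-plane. The necks are at the $g+1$ points of the orbit of $\gamma(\pi/2)$.

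\item[(C)] \emph{Genus $1$, small volume.} The pieces are $N\geq3$ balls centred at the points $\gamma(2\pi i/N)$, and $c_*=a_0(\pi/N)$. The group is generated by $\iota$, by $X_3\mapsto-X_3$ and by the rotation of angle $2\pi/N$ along $\gamma$. There are $N$ necks.

\item[(D)] \emph{Genus $g\geq2$, small volume.} Let $m=g-1$, let $N$ be large and as in Proposition \ref{Prop:Nonres}, and let $c_*=a_1(T_N)$. The group is generated by $\iota$ and by the map $\mathsf r$ which rotates the $(X_1,X_2)$-plane by $\pi/m$ and the $(X_3,X_4)$-plane by $2\pi/m$. The pieces are the tube around the great circle of the $(X_1,X_2)$-plane, a chain of balls $D_1,\dots,D_N$ centred on $\gamma((0,\pi))$, and the images of this chain under $\mathsf r,\dots,\mathsf r^{m-1}$.
\end{enumerate}

We put $k=2$ in (A) and $k=n$ otherwise. In (B) and (C) we define $\e>0$ by requiring that the gaps have length $2h\e$.

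In (D), the $m$ arcs $\mathsf r^j\gamma([0,\pi])$ are pairwise disjoint, so different chains are far apart when $N$ is large. The element $\tau=\mathsf r^m$ changes the sign of $X_1$ and $X_2$, and maps $\gamma(t)$ to $\gamma(\pi-t)$. We define $\e$ by $2T+2NR+2h(N+1)\e=\pi$. The $N+1$ gaps between the tube, $D_1,\dots,D_N$ and the tube again are given the lengths $2h\e_i$, where $\e_i=t_i\e$ and $(t_0,\dots,t_N)$ is a parameter in
\[
\cT=\Big\{t\in\rr^{N+1}:\ t_i=t_{N-i},\ \ \sum_it_i=N+1,\ \ |t_i-1|\leq\tfrac12\Big\}.
\]

In (B)--(D) the centre $o$ of a neck is the midpoint of its gap, and we write $2h\e_o$ for the length of the gap. In (A), $o$ and $\e_o=\e$ are chosen below. From now on, constants may depend on $n$, $g$ and $N$, but not on $c$ or $t$.

\begin{lemma}\label{Lem:Invariant}
Let $c=c_*$. In \textnormal{(A)--(C)}, a $G$-invariant Jacobi field on the disjoint union of the pieces is zero. In \textnormal{(D)}, it vanishes on the tube, and on $D_i$ it is a multiple of $J_i=KV_i$, where $V_i$ is the torsion function of $D_i$.
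\end{lemma}
\begin{proof}
For a ball centred at $P\in\gamma$, invariance under $\iota$ forces the vector $v$ of Proposition \ref{Prop:Tubes}(1) to be tangent to $\gamma$. The field is then a multiple of $KV=-a_0(\theta)\langle\omega,K(P)\rangle$. In (A)--(C), some element of $G$ fixes $P$ and moves $K(P)$, so $v=0$. The tube in (A) is covered by Proposition \ref{Prop:Tubes}(2). On the tube in (D), the mode $(1,1)$ is odd under $\tau$.
\end{proof}

Near a centre $o\in\gamma$ we use normal coordinates $x=(y,z)\in\rr^{k-1}\times\rr$ whose $z$-axis is $\gamma$. If $k=n$, these are coordinates on $\sss^n$. If $k=2$, they are coordinates on the hemisphere $\sss^n/O(n-1)$, at an interior point. In both cases $\iota$ acts by $(y,z)\mapsto(-y,z)$, the metric is Euclidean up to $O(|x|^2)$, and the volume element is a smooth positive multiple of $dx$. On $G$-invariant functions,
\begin{equation}\label{Eq:Laplace}
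\Delta=\Delta_x+O(|x|^2)D^2+O(1)D,
\end{equation}
with smooth coefficients. The two adjacent pieces $D_\pm$ meet the $z$-axis orthogonally at points $p_\pm=(0,\pm d_\pm)$. By Taylor's formula, their torsion functions satisfy
\begin{equation}\label{Eq:Taylor}
V_\pm=c(\pm z-d_\pm)+O_*(|x|^2)\qquad\text{for small }|x|\geq d_++d_- .
\end{equation}

In (A), the logarithm in \eqref{Eq:Ends} has to be matched by a Green function. Let $\rho_\pm$ be the distance from the orbit of $p_\pm$.

\begin{lemma}\label{Lem:Green}
In \textnormal{(A)} there are $G$-invariant functions $\Gamma_\pm$ on $\overline{D_\pm}\cap\{\rho_\pm>0\}$ and constants $\beta_\pm$ such that $\Delta\Gamma_\pm=0$, $\cB\Gamma_\pm=0$ and, at the scale $\rho_\pm$,
\[
\Gamma_\pm=-\log\rho_\pm+\beta_\pm+O_*(\rho_\pm^{1/2})\qquad\text{as }\rho_\pm\to0.
\]
These estimates, the constants $\beta_\pm$, and the derivatives of $\Gamma_\pm$ away from the singular orbit are bounded uniformly for $c$ near $c_*$.
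\end{lemma}

The proof is in Appendix \ref{Sec:AppA}. We extend $\Gamma_\pm$ invariantly, with the same estimates, to a neighbourhood of $D_\pm$ of width proportional to $\rho_\pm$. Since $\pi/2-R-T$ is small and positive, there is a unique small $\e>0$ with
\[
\frac\pi2-R-T=\e\Big(2\log\frac2\e+\beta_++\beta_-\Big).
\]
We choose $o$ in the gap so that
\begin{equation}\label{Eq:d}
d_\pm=\e\Big(\log\frac2\e+\beta_\pm\Big).
\end{equation}
In all four configurations, $\e\to0$ as $c\to c_*$.

\subsection{Matching}
Set $\ell=|\log\e|$ and $r_\e=\e^{2/3}$. The length scale on $\sss^n$ is
\[
\rho=(\e^2+d^2)^{1/2},
\]
where $d$ is the distance from the $G$-orbits of the centres; near a neck, $d=|x|$. Fix a smooth cutoff $\chi:\rr\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and put $\chi_\e=\chi(|x|/r_\e)$.

The inner solution at $o$ is $U^{\rm in}=c\,\e_oU(x/\e_o)$. The outer solution $U^{\rm out}$ on a piece is its torsion function in (B)--(D), and it is $V_\pm+c\e\Gamma_\pm$ in (A). We compare both with
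\[
W^\pm=\begin{cases}c\big(\pm z-\e\log(2|x|/\e)\big)&\text{if }k=2\\ c(\pm z-h\e_o)&\text{if }k=n.\end{cases}
\]
In the cone $\{\pm z>-|x|/10\}$, for $r_\e\leq|x|\leq4r_\e$, we have
\begin{equation}\label{Eq:Match}
U^{\rm in}-W^\pm=O_*(\e^{4/3}\ell),\qquad U^{\rm out}-W^\pm=O_*(\e^{4/3}\ell).
\end{equation}
The first estimate follows from \eqref{Eq:Ends}. The second follows from \eqref{Eq:Taylor} and, in (A), from Lemma \ref{Lem:Green}, \eqref{Eq:d} and $\log\rho_\pm=\log|x|+O_*(\e\ell/|x|+|x|^2)$.

We define $U_\e$ to be $U^{\rm in}$ for $d\leq r_\e$ and $U^{\rm out}$ for $d\geq2r_\e$. In between, on each of the two cones, it is $\chi_\e U^{\rm in}+(1-\chi_\e)U^{\rm out}$. We let $\Omega_\e$ be the region where these functions are positive. Finally we set
\[
\mu=|x|+(\e/|x|)^{1/2},\qquad e=\ell^2\min\{\rho^2,\e^{4/3}\}.
\]

\begin{proposition}\label{Prop:Approx}
For small $\e$, the pair $(\Omega_\e,U_\e)$ is smooth and $G$-invariant, $U_\e=0$ on $\partial\Omega_\e$, and the following properties hold.
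\begin{enumerate}
\item $U_\e=O_*(\rho)$, and $\overline{\Omega_\e}$ has uniformly bounded geometry at the scale $\rho$. Two of its points at distance $s\leq\e/C$ in $\sss^n$ are joined in $\overline{\Omega_\e}$ by a path of length at most $Cs$.
\item For fixed large $\Lambda$ and small $r_0$, the set $\Omega_\e\cap\{\Lambda\e\leq|x|\leq2r_0\}$ has two components, on which $U_\e=\pm cz+O_*(\mu|x|)$. Consequently, on this part of $\partial\Omega_\e$,
\[
z=O(\mu|x|),\qquad\nu=\mp\partial_z+O(\mu),\qquad H-1/c=O(\mu/|x|).
\]
\item $\Delta U_\e+1=O_*(e\rho^{-2})$ in $\Omega_\e$, and $|\nabla U_\e|^2-c^2=O_*(e\rho^{-1})$ on $\partial\Omega_\e$. If $k=n$, both vanish for $d\geq2r_\e$.
\item $\overline{\Omega_\e}$ is diffeomorphic to the handlebody of genus $g$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $d\leq r_\e$, the domain is the dilated neck in the coordinates $x$. By \eqref{Eq:Laplace}, the two errors in (3) are $O_*(1)$ and $O_*(\rho^2)$.

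For $r_\e\leq d\leq4r_\e$, \eqref{Eq:Match} shows that the boundary consists of two graphs, $O_*(\e^{4/3}\ell)$-close to $\{W^\pm=0\}$. In particular they are at distance at least $\e/C$ from each other. We have $\Delta_xW^\pm=0$, and on these graphs $z=O_*(\e\ell)$ and $|DW^\pm|^2=c^2+O_*(\e^2\ell/\rho^2)$. Together with \eqref{Eq:Laplace} and \eqref{Eq:Match}, this gives (3).

For $d\geq2r_\e$ and $k=n$, the pair coincides with the exact pieces, which are at distance at least $\e/C$ from one another. For $d\geq2r_\e$ and $k=2$, the boundary is a normal graph over $\partial D_\pm$ of height
\[
w=\e\Gamma_\pm+O_*(\e^2\ell^2/\rho).
\]
Thus $w\leq(\frac23+o(1))\e\ell$, while $\operatorname{dist}(D_+,D_-)=(2+o(1))\e\ell$ by \eqref{Eq:d}. So the two sheets are again separated. The function $\Delta\Gamma_\pm=O_*(\rho^{-2})$ vanishes on $D_\pm$ and $|w|\leq C\e\ell$, whence $\Delta U_\e+1=O_*(\e^2\ell/\rho^3)$ in $\Omega_\e$. On $\partial D_\pm$ we have $\partial_\nu V_\pm=-c$ and $\partial_\nu^2V_\pm=cH-1$. Therefore, on the graph,
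\begin{align*}
|\nabla U_\e|^2-c^2&=-2cw(cH-1)-2c^2\e\,\partial_\nu\Gamma_\pm+O_*(\e^2\ell^2/\rho^2)\\
&=-2c^2\e\,\cB\Gamma_\pm+O_*(\e^2\ell^2/\rho^2)=O_*(\e^2\ell^2/\rho^2).
\end{align*}
Since $\e^2/\rho\leq\e^{4/3}$ in this region, (3) is proved.

The above description of the three regions proves (1). Item (2) follows from \eqref{Eq:Ends}, \eqref{Eq:Taylor} and Lemma \ref{Lem:Green}, because $\e\log(|x|/\e)\leq C\mu|x|$ for $|x|\geq\e$, and $\e\ell\leq C\mu|x|$ for $|x|\geq r_\e$.

It remains to prove (4). If $k=n$, each neck is a $1$-handle, by Theorem \ref{Thm:Neck}(1), and $\Omega_\e$ is orientable. In (B) we join two balls by $g+1$ handles. In (C) we join $N$ balls cyclically. In (D) each of the $g-1$ chains adds one handle to $\sss^1\times\overline{B^{n-1}}$.

In (A) we look at the hemisphere $\sss^n/O(n-1)$. The ball projects to a half-disc based on the boundary circle, and the tube to an interior disc. The neck is a band joining them, away from the boundary circle. Their union is diffeomorphic to the half-disc by a map which is the identity near the boundary circle. This map lifts to a diffeomorphism from $\overline{\Omega_\e}$ to a closed ball.
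\end{proof}

\section{Gluing argument}\label{Sec:Gluing}

Fix $\alpha\in(0,1)$, and put $\delta=0$ if $k=2$ and $\delta=\frac12$ if $k=n$. We denote
\begin{itemize}
\item by $\|f\|_{j,s}$ the supremum, over $P$, of $\rho(P)^s$ times the $C^{j,\alpha}$ norm of $f$ on the intrinsic ball of $\overline{\Omega_\e}$ (or of $\partial\Omega_\e$) with centre $P$ and radius $\rho(P)/C$, the metric being rescaled by $\rho(P)^{-2}$;
\item by $\cX$ the space of $G$-invariant functions in $C^{2,\alpha}(\overline{\Omega_\e})$, with norm $\|\phi\|=\|\phi\|_{2,\delta}$;
\item by $\cY$ the space of $G$-invariant pairs $f=(f_1,f_2)\in C^{0,\alpha}(\overline{\Omega_\e})\times C^{1,\alpha}(\partial\Omega_\e)$, with norm $\|f\|=\|f_1\|_{0,\delta+2}+\|f_2\|_{1,\delta+1}$;
\item by $\mathbb L:\cX\to\cY$ the operator $\mathbb L\phi=(\Delta\phi,\cB\phi)$.
\end{itemize}

In (A)--(C) let $\cK=\{0\}$. In (D), fix a radial cutoff $\eta_i\geq0$ about the centre of $D_i$, with the same nonzero profile for all $i$, supported where $|\nabla V_i|<c/4$. Let $\cK$ be the space of $G$-invariant functions $\xi$ which are supported in the balls and have the form
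\[
\xi=\lambda_i\eta_iJ_i\quad\text{on }D_i,\qquad\lambda_i\in\rr .
\]
Since $\tau$ reverses $K$, invariance means that $\lambda_{N+1-i}=-\lambda_i$. Let $\cX^\perp$ be the $L^2$-orthogonal complement of $\cK$ in $\cX$.

\subsection{Functional properties}

\begin{proposition}\label{Prop:Linear}
For small $\e$ and every $f\in\cY$ there is a unique pair $(\phi,\xi)\in\cX^\perp\times\cK$ with $\mathbb L\phi=f+(\xi,0)$. Moreover,
\[
\|\phi\|+\|\xi\|_{L^\infty}\leq C\e^{-1/16}\|f\| .
\]
\end{proposition}
\begin{proof}
The operator $\mathbb L$ is a compact perturbation of the isomorphism $(\Delta,\partial_\nu+1)$. Hence $(\phi,\xi)\mapsto\mathbb L\phi-(\xi,0)$ has index zero on $\cX^\perp\times\cK$, and it suffices to prove the estimate. If it fails, there is a sequence with $\e\to0$ along which
\[
\|\phi\|+\|\xi\|_{L^\infty}=1,\qquad\e^{-1/16}\|f\|\to0 .
\]
We pass to subsequences freely. We shall show that $\xi\to0$ and $\sup\rho^\delta|\phi|\to0$. This contradicts the Schauder estimates, which are uniform by Proposition \ref{Prop:Approx}(1).

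\smallskip
\emph{Step 1: away from the necks.} On each limit piece, and away from the neck orbits, $(\phi,\xi)$ converges to a solution of $\Delta\phi_\infty=\xi_\infty$, $\cB\phi_\infty=0$, with $|\phi_\infty|\leq Cd^{-\delta}$. The singularities are removable, because $\delta<k-2$ if $k\geq3$, and $\phi_\infty$ is bounded if $k=2$.

In (D), Green's formula against $J_i$ gives $\lambda_i\int\eta_iJ_i^2=0$ in the limit, so $\xi_\infty=0$. Thus in all cases $\phi_\infty$ is a $G$-invariant Jacobi field, orthogonal to the limit of $\cK$. By Lemma \ref{Lem:Invariant}, $\phi_\infty=0$. Hence $\xi\to0$, and $\phi\to0$ uniformly on $\{d\geq r\}$ for every $r>0$.

\smallskip
\emph{Step 2: on the necks.} The functions $\e_o^\delta\phi(\e_ox)$ converge locally in $C^2$ to a Jacobi field $\widehat\phi$ of $\cN$. It is even in $y$ and satisfies $|\widehat\phi|\leq C(1+|x|)^{-\delta}$. By Proposition \ref{Prop:NeckKernel}, $\widehat\phi=0$ if $k=n$, while $\widehat\phi=\lambda Z$ with $Z=\partial_zU$ and $\lambda\in\rr$ if $k=2$.

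\smallskip
\emph{Step 3: if $k=2$, then $\lambda=0$.} Use the test function
\[
v=\chi(|x|/r_0)\,\big(\chi_\e Z(x/\e)\pm(1-\chi_\e)\big)\log\rho ,
\]
where the sign is that of the end. Since $|v|\leq C\ell$, Green's formula gives
\begin{equation}\label{Eq:Test}
\Big|\int_{\Omega_\e}\phi\,\Delta v-\int_{\partial\Omega_\e}\phi\,\cB v\Big|=\Big|\int_{\Omega_\e}vf_1-\int_{\partial\Omega_\e}vf_2\Big|\leq C\ell^2\|f\|\to0 .
\end{equation}
We compute the limit of the left-hand side, recalling that $|\phi|\leq1$.

By Step 1, the region $|x|\geq r_0$ contributes $o(1)$. For $r_\e\leq|x|\leq r_0$ we use $Z=\pm1+O_*(|x|^{-1})$ on the ends of $\cN$, together with \eqref{Eq:Laplace} and Proposition \ref{Prop:Approx}(2), to get
\[
|\Delta v|\leq\frac C{|x|}+\frac{C\e\ell}{|x|^3},\qquad|\cB v|\leq C\big|\log|x|\big|+\frac{C\e^{1/2}\ell}{|x|^{3/2}} .
\]
The terms containing $\e$ have integrals $O(\e^{1/6}\ell)$. The others are integrable and independent of $\e$. So, by Step 1, this region also contributes $o(1)$.

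For $|x|\leq r_\e$, write $v=(\log\e)Z(x/\e)+w(x/\e)$, with $w=\frac12Z\log(1+|x|^2)$. Since $Z$ is a Jacobi field of $\cN$,
\[
\Delta v=\e^{-2}(\Delta_xw)(x/\e)+O(\ell/\rho),\qquad\cB v=\e^{-1}(\cB_0w)(x/\e)+O(\ell).
\]
The remainders have integrals $O(\ell r_\e)$. At infinity in $\cN$, we have $\Delta_xw=O(|x|^{-3})$ and $\cB_0w=Z\,x\cdot\nu/(1+|x|^2)=O(|x|^{-2}\log|x|)$, and both are integrable. By dominated convergence, the expression in \eqref{Eq:Test} converges to a positive multiple of $|\lambda|$ times
\begin{align*}
\int_{\cN}Z\Delta_xw-\int_{\partial\cN}Z\cB_0w&=\lim_{r\to\infty}\int_{\cN\cap\{|x|=r\}}(Z\partial_rw-w\partial_rZ)\\
&=\lim_{r\to\infty}\int_{\cN\cap\{|x|=r\}}\frac{Z^2r}{1+r^2}=2\pi .
\end{align*}
Hence $\lambda=0$.

\smallskip
\emph{Step 4: the intermediate region.} On each component of $\Omega_\e\cap\{\Lambda\e\leq|x|\leq r_0\}$, for a small fixed $\kappa>0$, set
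\[
\begin{array}{lll}
b=\psi_{-1/2,-\kappa},&\omega=|x|^{-1/2}&\text{if }k=n,\\[2pt]
b=2-\psi_{1/8,\kappa}-\e^{1/8}\psi_{-1/8,\kappa},\quad&\omega=|x|^{1/8}+(\e/|x|)^{1/8}\quad&\text{if }k=2 .
\end{array}
\]
Take $\Lambda$ large and $r_0$ small, independently of $\e$, so that $\xi=0$ in this region. Then $b$ is comparable to $\rho^{-\delta}$. By \eqref{Eq:psi}, \eqref{Eq:Laplace} and Proposition \ref{Prop:Approx}(2),
\[
-\Delta b\geq\frac{\omega}{C|x|^2},\qquad\cB b\geq\frac{\kappa\omega-C\mu(\omega+b)}{|x|}\geq\frac{\kappa\omega}{2|x|}.
\]
For $k=2$ the last inequality uses $\mu\leq2\omega^4$. In both cases $\omega\geq\e^{1/16}\rho^{-\delta}$. Lemma \ref{Lem:Comparison} therefore gives, in this region,
\[
\rho^\delta|\phi|\leq C\sup_{|x|\in\{\Lambda\e,\,r_0\}}\rho^\delta|\phi|+C\e^{-1/16}\|f\| .
\]
The right-hand side tends to zero by Steps 1--3. Thus $\sup_{\Omega_\e}\rho^\delta|\phi|\to0$, as required.
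\end{proof}

\subsection{Operator $\cF$}
A single function $\phi$ will describe the perturbation of both the domain and the solution. Let
\[
\Xi=\big(1-\chi(3|\nabla U_\e|/c)\big)\frac{\nabla U_\e}{|\nabla U_\e|^2}.
\]
This vector field is smooth and $G$-invariant, and $\Xi=O_*(1)$. Moreover, $\Xi U_\e=1$ near $\partial\Omega_\e$, and $\Xi=0$ near the supports of the elements of $\cK$. For $\phi$ in
\[
\mathcal U=\{\phi\in\cX:\ \|\phi\|\leq\e^{1+\delta+1/12}\}
\]
let $\Psi_\phi(P)=\exp_P(-\phi(P)\Xi(P))$. Since $\rho\geq\e$,
\begin{equation}\label{Eq:Small}
\e^{-1}|\phi|+|\nabla\phi|+\rho|\nabla^2\phi|\leq C\e^{1/12}.
\end{equation}
So $\Psi_\phi$ is $C^1$-close to the identity and moves points by $o(\e)$. By Proposition \ref{Prop:Approx}(1), it is an embedding of $\overline{\Omega_\e}$. On $\Omega^\phi=\Psi_\phi(\Omega_\e)$ define $u^\phi$ by
\[
u^\phi\circ\Psi_\phi=U_\e+(1-\Xi U_\e)\phi .
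\]
Then $u^\phi=0$ on $\partial\Omega^\phi$. We set
\[
\cF(\phi)=\Big((\Delta u^\phi+1)\circ\Psi_\phi,\ \ \frac{c^2-|\nabla u^\phi|^2}{2c}\circ\Psi_\phi\Big|_{\partial\Omega_\e}\Big)\in\cY .
\]

\begin{lemma}\label{Lem:F}
Write $\cF(\phi)=\cF(0)+\mathbb L\phi+\cQ(\phi)$. For $\phi,\phi'\in\mathcal U$,
\[
\|\cF(0)\|\leq C\ell^2\e^{1+\delta+1/6},\qquad\|\cQ(\phi)-\cQ(\phi')\|\leq C\e^{1/12}\|\phi-\phi'\| .
\]
\end{lemma}
\begin{proof}
By Proposition \ref{Prop:Approx}(3), $\|\cF(0)\|\leq C\ell^2\e^{4/3+2\delta/3}$, which gives the first bound for $\delta\in\{0,\frac12\}$.

Differentiating the definition of $u^{s\phi}$ gives $\partial_s|_{s=0}u^{s\phi}=\phi$. On $\partial\Omega_\e$ we have $\nabla U_\e=-|\nabla U_\e|\nu$ and $\Xi(|\nabla U_\e|^2/2)=\partial_\nu^2U_\e=\Delta U_\e+H|\nabla U_\e|$. Hence
\[
D\cF(0)\phi=\Big(\Delta\phi-\phi\,\Xi(\Delta U_\e),\ \ \frac{|\nabla U_\e|}c(\partial_\nu\phi+H\phi)+\frac{\Delta U_\e}c\phi\Big).
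\]
Proposition \ref{Prop:Approx}(3) gives $\|D\cF(0)-\mathbb L\|\leq C\sup(e/\rho)\leq C\ell^2\e^{2/3}$.

Now rescale the ball around a point $P$ by $\rho_0=\rho(P)$. The expressions $\rho_0\cF_1$ and $\cF_2$ become smooth functions of the point and of the $2$-jet, respectively the $1$-jet, of $\phi/\rho_0$. Their derivatives are uniformly bounded, by Proposition \ref{Prop:Approx}(1). The rescaled $C^{2,\alpha}$ norm of $\phi/\rho_0$ is at most $C\rho_0^{-1-\delta}\|\phi\|\leq C\e^{1/12}$. Therefore $\|D\cF(\phi)-D\cF(0)\|\leq C\e^{1/12}$ on $\mathcal U$, and the second bound follows.
\end{proof}

\begin{proposition}\label{Prop:Solve}
For small $\e$ there is a unique pair $(\phi,\xi)\in(\mathcal U\cap\cX^\perp)\times\cK$ such that $u=u^\phi$ satisfies
\begin{equation}\label{Eq:Modified}
\Delta u+1=\xi\ \text{ in }\Omega^\phi,\qquad u=0\ \text{ and }\ |\nabla u|=c\ \text{ on }\partial\Omega^\phi .
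\end{equation}
In \textnormal{(D)}, for fixed $c$, the solution depends continuously on $t\in\cT$.
\end{proposition}
\begin{proof}
Since $\Psi_\phi$ is the identity near the support of $\xi$, system \eqref{Eq:Modified} is equivalent to
\[
\mathbb L\phi=-\cF(0)-\cQ(\phi)+(\xi,0).
\]
Proposition \ref{Prop:Linear} turns this into a fixed point problem on $\mathcal U\cap\cX^\perp$. By Lemma \ref{Lem:F}, the map has Lipschitz constant $C\e^{1/12-1/16}=o(1)$. Its value at $0$ has norm at most $C\ell^2\e^{1+\delta+5/48}=o(\e^{1+\delta+1/12})$. So it is a contraction, and its fixed point lies in the interior of $\mathcal U$.

In (D), the pair $(\Omega_\e,U_\e)$ and the space $\cK$ depend smoothly on $t$. Identify nearby domains by $G$-equivariant diffeomorphisms. The linearized problem at the fixed point is invertible, so the implicit function theorem and uniqueness give continuity.
\end{proof}

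\subsection{Proof of Theorem \ref{Thm:Main}}
In (A)--(C) we have $\xi=0$. In (D) we remove $\xi$ by a flux argument, in the spirit of the balancing formula of \cite{KKS}.

\begin{proposition}\label{Prop:Balance}
In \textnormal{(D)}, for every $c<c_*$ close to $c_*$ there is $t\in\cT$ for which $\xi=0$.
\end{proposition}
\begin{proof}
Let $u$ solve \eqref{Eq:Modified}, and consider the vector field
\[
\mathcal P=(Ku)\nabla u-\Big(\frac{|\nabla u|^2}2+\frac{c^2}2-u\Big)K .
\]
Since $K$ is a Killing field, $\operatorname{div}\mathcal P=(\Delta u+1)Ku=\xi Ku$. On $\partial\Omega^\phi$ we have $\nabla u=\pm c\nu$, so $\langle\mathcal P,\nu\rangle=0$.

Let $\Sigma=\cN\cap\{z=0\}$, a ball of dimension $n-1$. For $0\leq i\leq N$, let $\Sigma_i$ be the image under $\Psi_\phi$ of the cross-section $\e_i\Sigma$ of the $i$-th neck along $\gamma$. Let $\Phi_i$ be the flux of $\mathcal P$ through $\Sigma_i$, in the direction of $\gamma'$. On $\Sigma$ we have $\partial_zU=0$, and on $\Sigma_i$ we have $K=\partial_z+O(\e)$ and $u=O(\e)$. By \eqref{Eq:Small}, uniformly in $t$,
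\begin{equation}\label{Eq:Flux}
\Phi_i=-c^2\e^{n-1}\big(I\,t_i^{n-1}+o(1)\big),\qquad I=\frac12\int_\Sigma(|\nabla U|^2+1)>0 .
\end{equation}
On the support of $\eta_i$ we have $u=V_i+\phi$. The divergence theorem between $\Sigma_{i-1}$ and $\Sigma_i$ then gives
\[
\Phi_i-\Phi_{i-1}=\lambda_i\Big(\int\eta_iJ_i^2+o(1)\Big),\qquad1\leq i\leq N .
\]
Put $M=\lfloor N/2\rfloor$. Since $\lambda_{N+1-i}=-\lambda_i$, it suffices to solve $\Phi_i=\Phi_0$ for $1\leq i\leq M$.

The set $\cT$ is compact, convex and of dimension $M$. By \eqref{Eq:Flux}, the continuous map $t\mapsto-(c^2I\e^{n-1})^{-1}(\Phi_i-\Phi_0)_{i=1}^M$ converges uniformly on $\cT$ to
\[
t\mapsto(t_i^{n-1}-t_0^{n-1})_{i=1}^M .
\]
The limit vanishes only at the interior point $(1,\dots,1)$, where its differential is invertible. So it has nonzero Brouwer degree, and the required $t$ exists for small $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
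Fix one of the four configurations. For every $c<c_*$ close to $c_*$, Propositions \ref{Prop:Solve} and \ref{Prop:Balance} give a $C^{2,\alpha}$ domain $\Omega=\Omega^\phi$ and a function $u$ satisfying \eqref{Eq:Modified} with $\xi=0$. By the maximum principle $u>0$, so $\partial_\nu u=-c$ and $\Omega$ is a Serrin domain. Its boundary is real analytic by \cite{KN}. Since $c=|\Omega|/|\partial\Omega|$, different values of $c$ give non-congruent domains.

By Proposition \ref{Prop:Approx}(4), $\overline\Omega$ is a handlebody of genus $g$, and its boundary is connected because $n\geq3$. By \eqref{Eq:Small} and \eqref{Eq:Hneg}, the mean curvature of $\partial\Omega$ is at most $-1/(C\e)$ at the waist of a neck, while it stays bounded on $\{d\geq r_0\}$. Hence it is not constant.

Configuration (A) settles the case $g=0$. As $c\to c_*$, the volume of $\Omega$ tends to the total volume of the limit pieces. In (B) this is $|\sss^n|$. In (C) and (D) it is $O(N^{1-n})$, and $N$ can be taken arbitrarily large. This completes the proof for $g\geq1$.
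\end{proof}

\begin{remark}\label{Rmk:Intrinsic}
For $n=3$, the boundary is not even intrinsically isometric to a geodesic sphere or to a Clifford torus. It always contains a region $C^2$-close to part of a geodesic sphere, where the Gauss curvature is at least $1/2$. For $g=0$ it also contains a region $C^2$-close to part of a Clifford torus, where the Gauss curvature is close to $0$. For $g\geq1$ it is not a topological sphere.
\end{remark}

\appendix

\section{Technical tools}\label{Sec:AppA}

\begin{lemma}\label{Lem:Comparison}
Let $\mathcal A$ be a bounded domain whose boundary is the union of a relatively open smooth part $S$ and a closed part $S'$. Let $\cB$ be an operator on $S$ of the form $\partial_\nu$ plus multiplication by a function. Let $b,\phi\in C^2(\overline{\mathcal A})$, with $b>0$ on $\overline{\mathcal A}$, $-\Delta b>0$ in $\mathcal A$ and $\cB b>0$ on $S$. If, for some $M\geq0$,
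\[
|\Delta\phi|\leq-M\Delta b\ \text{ in }\mathcal A,\qquad|\cB\phi|\leq M\cB b\ \text{ on }S,\qquad|\phi|\leq Mb\ \text{ on }S',
\]
then $|\phi|\leq Mb$ in $\mathcal A$.
\end{lemma}
\begin{proof}
Otherwise, after possibly changing the sign of $\phi$, we have $M'=\max(\phi/b)>M$. The function $w=M'b-\phi\geq0$ vanishes at a point outside $S'$. If this point is interior, then $0\leq\Delta w\leq(M'-M)\Delta b<0$ there. If it lies on $S$, then $0\geq\partial_\nu w=\cB w\geq(M'-M)\cB b>0$ there. Both are impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:Green}]
We drop the subscript $\pm$ from $D$ and $p$. Let $\Gamma^0=-\chi(\rho_\pm/r_1)\log\rho_\pm$, with $r_1$ small and fixed. In the orbit space, $p$ lies on a smooth boundary curve, so $\partial_\nu\log\rho_\pm=O_*(1)$ on $\partial D$. With \eqref{Eq:Laplace}, in coordinates centred at $p$, this gives
\[
\Delta\Gamma^0=O_*(\rho_\pm^{-1}),\qquad\cB\Gamma^0=O_*(1+|\log\rho_\pm|).
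\]
The orbit of $p$ has codimension two. So the first function belongs to $L^{3/2}(D)$, and the second is the trace of a function in $W^{1,3/2}(D)$.

By Lemma \ref{Lem:Invariant} and the Fredholm alternative, $(\Delta,\cB)$ is invertible on $G$-invariant functions in $W^{2,3/2}(D)$ when $c=c_*$. It is therefore uniformly invertible for $c$ near $c_*$. We obtain an invariant function $\Gamma^1$, uniformly bounded in $W^{2,3/2}(D)$, such that $\Gamma_\pm=\Gamma^0+\Gamma^1$ satisfies the homogeneous equations away from the orbit.

Near the orbit, $\Gamma^1$ is a function of two variables, so it belongs to $C^{0,2/3}$ by the Sobolev embedding. Set $\beta_\pm=\Gamma^1(p)$. The Schauder estimates on dyadic annuli give $\Gamma^1-\beta_\pm=O_*(\rho_\pm^{2/3})$. Away from the orbit, they give uniform bounds for all derivatives.
\end{proof}

\section{Proof of Proposition \ref{Prop:Nonres}}\label{Sec:AppB}

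Here $p=1$ and $q=n-2$, and $T_N\to0$ as $N\to\infty$. Let $T$ be small. On $(0,T)$, the difference $W_{ij}-W_{11}$ is positive if $i\geq2$, or if $i=1$ and $j\geq2$. It is negative for $(i,j)=(1,0)$, $(0,0)$ and $(0,1)$. By \eqref{Eq:sigma}, it only remains to consider the modes $(0,j)$ with $j\geq2$.

Put $s=(jT)^2$ and $l(t)=L_{0j}(Tt)$, normalized by $l(0)=1$. Then
\[
(\widetilde A\,l')'=\frac{s\widetilde A\,l}{\cos^2(Tt)},\qquad l'(0)=0,\qquad\widetilde A(t)=\Big(\frac{\sin(Tt)}T\Big)^{n-2}\cos(Tt).
\]
We regard $s\geq0$ as a real parameter. Written as a Volterra equation, this problem shows that $S(s,T)=l'(1)/l(1)$ is smooth and even in $T$ near $T=0$. Moreover,
\[
\partial_sS=\frac1{\widetilde A(1)l(1)^2}\int_0^1\frac{\widetilde A\,l^2}{\cos^2(Tt)}\,dt>0 .
\]
The condition $\sigma_{0j}(T)=0$ reads
\begin{equation}\label{Eq:Res}
S(s,T)=\frac{Ta_1'(T)}{a_1(T)}=1+O(T^2).
\end{equation}

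For $T=0$, the function $f=l'/l\geq0$ satisfies $(t^{n-2}f)'=t^{n-2}(s-f^2)$. Hence $f\leq st/(n-1)$, and inserting this bound in the equation gives
\[
S(s,0)\geq\frac s{n-1}-\frac{s^2}{(n-1)^2(n+1)} .
\]
The right-hand side is at least $1$ for $s=2(n-1)$, and $S(0,0)=0$. So there is a unique $s_*\in(0,2(n-1)]$ with $S(s_*,0)=1$. By the implicit function theorem and monotonicity in $s$, the only solution of \eqref{Eq:Res} for small $T$ is $s=s_*+O(T^2)$. Thus
\begin{equation}\label{Eq:j}
\sigma_{0j}(T)=0\quad\Longrightarrow\quad j=\frac{\sqrt{s_*}}T+O(T).
\end{equation}

From $a_0(R_N)=a_1(T_N)$ we get $R_N=\frac n{n-1}T_N(1+O(T_N^2))$, and therefore
\[
\frac\pi{2T_N}=1+\frac n{n-1}N+O(1/N).
\]
Suppose that for every large $N$ there is an integer $j_N$ with $\sigma_{0j_N}(T_N)=0$. By \eqref{Eq:j},
\[
j_N=b+\frac{nb}{n-1}N+o(1),\qquad\text{where}\quad0<b=\frac{2\sqrt{s_*}}\pi\leq\frac{2\sqrt{2(n-1)}}{\pi}<n-1 .
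\]
Letting $N\to\infty$ in $j_{N+1}-j_N$ shows that $nb/(n-1)$ is an integer. Then $b$, being the limit of the integers $j_N-\frac{nb}{n-1}N$, is an integer too. Their difference $b/(n-1)$ is an integer in $(0,1)$, which is absurd. \qed

\begin{thebibliography}{99}

\bibitem{BK} J.~Basulto and N.~Kamburov. One-phase free boundary solutions of finite Morse index. \emph{J. Differential Equations}, 2024.

\bibitem{BS} A.~Bisterzo and S.~Sakaguchi. Non-isoparametric Serrin domains of $\sss^3$ with connected toric boundary. arXiv:2511.16531.

\bibitem{Bu} A.~Butscher. Gluing constructions amongst constant mean curvature hypersurfaces in the $(n+1)$-sphere. arXiv:math/0703469.

\bibitem{DDMW} J.~D\'avila, M.~del Pino, M.~Musso and M.~H.~Wheeler. Overhanging solitary water waves. arXiv:2409.01182.

\bibitem{DS} D.~De Silva. Free boundary regularity for a problem with right hand side. \emph{Interfaces Free Bound.}, 13:223--238, 2011.

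\bibitem{EM19} J.~M.~Espinar and L.~Mazet. Characterization of $f$-extremal disks. \emph{J. Differential Equations}, 266:2052--2077, 2019.

\bibitem{FMW} M.~M.~Fall, I.~A.~Minlend and T.~Weth. Serrin's overdetermined problem on the sphere. \emph{Calc. Var. Partial Differential Equations}, 57, 2018.

\bibitem{FFS} X.~Fern\'andez-Real, E.~Florit-Simon and J.~Serra. Finite index solutions to the Bernoulli problem in three dimensions are axially symmetric. arXiv:2605.07913.

\bibitem{HHP} L.~Hauswirth, F.~H\'elein and F.~Pacard. On an overdetermined elliptic problem. \emph{Pacific J. Math.}, 250:319--334, 2011.

\bibitem{HM} L.~Hauswirth and P.~Mira. All Serrin bands are unduloidal. arXiv:2610.20581.

\bibitem{HKM} C.~Hines, J.~Kolesar and P.~McGrath. New homogeneous solutions for the one-phase free boundary problem. arXiv:2509.09409.

\bibitem{Ka90} N.~Kapouleas. Complete constant mean curvature surfaces in Euclidean three-space. \emph{Ann. of Math.}, 131:239--330, 1990.

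\bibitem{KN} D.~Kinderlehrer and L.~Nirenberg. Regularity in free boundary problems. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 4:373--391, 1977.

\bibitem{KKS} N.~Korevaar, R.~Kusner and B.~Solomon. The structure of complete embedded surfaces with constant mean curvature. \emph{J. Differential Geom.}, 30:465--503, 1989.

\bibitem{KP98} S.~Kumaresan and J.~Prajapat. Serrin's result for hyperbolic space and sphere. \emph{Duke Math. J.}, 91:17--28, 1998.

\bibitem{LWW} Y.~Liu, K.~Wang and J.~Wei. On smooth solutions to one phase free boundary problem in $\rr^n$. \emph{Int. Math. Res. Not.}, 2021. arXiv:1705.07345.

\bibitem{LWWY} Y.~Liu, K.~Wang, J.~Wei and W.~Yang. The one-phase problem: nondegeneracy and uniqueness of two-ended solutions. arXiv:2612.09595.

\bibitem{Mo91} R.~Molzon. Symmetry and overdetermined boundary value problems. \emph{Forum Math.}, 3:143--156, 1991.

\bibitem{RSW} D.~Ruiz, P.~Sicbaldi and J.~Wu. Overdetermined elliptic problems in nontrivial contractible domains of the sphere. \emph{J. Math. Pures Appl.}, 180, 2023. arXiv:2210.10826.

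\bibitem{Se71} J.~Serrin. A symmetry problem in potential theory. \emph{Arch. Rational Mech. Anal.}, 43:304--318, 1971.

\bibitem{Sh00} V.~E.~Shklover. Schiffer problem and isoparametric hypersurfaces. \emph{Rev. Mat. Iberoamericana}, 16:529--569, 2000.

\bibitem{We71} H.~F.~Weinberger. Remark on the preceding paper of Serrin. \emph{Arch. Rational Mech. Anal.}, 43:319--320, 1971.

\end{thebibliography}

\end{document}
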